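\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cDb}{\overline{\mathcal D}}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}

\title[The sharp range for injectivity almost everywhere]{The sharp range for injectivity almost everywhere of weak limits of Sobolev homeomorphisms}
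\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs $(n,p)$ for which every weak limit of $W^{1,p}$ homeomorphisms in $\rn$ with positive Jacobian is injective almost everywhere. This happens if and only if $p>\lfloor n/2\rfloor$, or $p=\lfloor n/2\rfloor$ and $n\le 4$. For all other pairs, every $W^{1,p}$ mapping of a bounded Lipschitz domain is a weak limit of diffeomorphisms. The proof for $n=4$, $p=2$ also shows that the Jacobian of a $W^{1,2}$ homeomorphism in $\R^4$ cannot change sign.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rn$ be open, $n\ge2$, and let $1\le p<\infty$. A deformation $f\colon\Omega\to\rn$ in Nonlinear Elasticity should not send two parts of the body to the same place. Since the work of Ball \cite{Ball} and of Ciarlet and Ne\v cas \cite{CN}, a standard form of this requirement is \emph{injectivity almost everywhere}: $f$ is one-to-one outside a null set. Homeomorphisms have this property, but the direct method produces only their weak limits. These limits were characterized in the plane in \cite{IO,DPP}, and they serve as admissible deformations for example in \cite{CDH}. We ask for which $n$ and $p$ they remain injective a.e.

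For $p>n-1$ and $J_f>0$ a.e.\ injectivity follows from the (INV) condition of M\"uller and Spector \cite{MS}. Bouchala, Hencl and Molchanova \cite{BHM} showed that for $p>n-1$, without any assumption on $J_f$, the points with more than one preimage form a set of dimension at most $n-1$. For $p\le n-1$, $n\ge3$, they constructed a strong limit of homeomorphisms for which a set of positive measure consists of points whose preimages are continua. Bouchala, Hencl and Zhu \cite{BHZ} observed that this mapping becomes injective after the removal of a null set from the domain. They proved that weak limits with $J_f>0$ a.e.\ are injective a.e.\ if $n\le3$ or $p>\lfloor n/2\rfloor$, and they asked whether this range is sharp and whether there are counterexamples below it.

We answer this question for all $n$ and $p$. The correct condition is
\begin{equation}\label{R}
p>\lfloor n/2\rfloor,\qquad\text{or}\qquad p=\lfloor n/2\rfloor\ \text{ and }\ n\le4 .
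\end{equation}
It fails exactly for $n=4$, $p<2$, and for $n\ge5$, $p\le\lfloor n/2\rfloor$. We write $Q=(-1,1)^n$. For an open set $U$ we denote by $\cD(U)$ the group of $C^\infty$ diffeomorphisms of $\rn$ that equal the identity outside a compact subset of $U$.

\begin{thm}\label{main}
Assume \eqref{R} and let $f\colon\Omega\to\rn$ be a weak limit in $W^{1,p}(\Omega,\rn)$ of a sequence of Sobolev homeomorphisms. Then there is a null set $N\subset\Omega$ such that $f$ is one-to-one on $\{J_f\ne0\}\setminus N$ and a.e.\ $y\in\rn$ has at most one preimage in $\Omega\setminus N$. In particular, $f$ is injective a.e.\ if $J_f>0$ a.e.

If \eqref{R} fails, then there is a continuous mapping $f\colon\overline Q\to\overline Q$, with $f(x)=x$ on $\partial Q$ and $J_f>0$ a.e., which is a weak limit in $W^{1,p}$ of diffeomorphisms $f_k\in\cD(Q)$ and which is not one-to-one on any set of full measure.
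\end{thm}

The negative part is new for every pair $(n,p)$ that it covers. The positive part is new for $n=4$, $p=2$; for the other pairs it is essentially the theorem of \cite{BHZ}. The counterexample comes from a complete description of the weak limits when \eqref{R} fails.

\begin{thm}\label{dense}
Assume that \eqref{R} fails.
\begin{enumerate}[\rm(i)]
\item The weak limits in $W^{1,p}(Q,\rn)$ of sequences in $\cD(Q)$ are exactly the mappings $f\in\id+W^{1,p}_0(Q,\rn)$ with $f(x)\in\overline Q$ for a.e.\ $x$.
\item If $\Omega$ is a bounded Lipschitz domain, then every $f\in W^{1,p}(\Omega,\rn)$ is a weak limit in $W^{1,p}(\Omega,\rn)$ of a sequence in $\cD(\rn)$.
\end{enumerate}
\end{thm}

An analogue in $L^p$, with no control of derivatives, is due to Brenier and Gangbo \cite{BG}. Theorem \ref{dense} implies that the weak and the strong closure differ, both for homeomorphisms and for diffeomorphisms, whenever \eqref{R} fails (Remark \ref{strong}). In this range it answers Open problems 7 and 8 of Hencl \cite{H}. For $n=3$, $p=2$ the two closures of homeomorphisms were known to differ by \cite{DHM}.

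The same condition governs orientation.

\begin{thm}\label{sign}
Assume \eqref{R} and let $f$ be a weak limit in $W^{1,p}(\Omega,\rn)$ of sense-preserving homeomorphisms. Then $J_f\ge0$ a.e. In particular, a homeomorphism $f\in W^{1,2}_{\rm loc}(\Omega,\R^4)$ of a domain $\Omega\subset\R^4$ satisfies $J_f\geq0$ a.e.\ or $J_f\le0$ a.e.

If \eqref{R} fails, then a reflection of $Q$ is a weak limit in $W^{1,p}$ of sense-preserving diffeomorphisms.
\end{thm}

For $n\le3$ or $p>\lfloor n/2\rfloor$ the first assertion is due to Hencl and Mal\'y \cite{HM} for a single homeomorphism and to Hencl and Onninen \cite{HO} for weak limits. For $n\ge4$ and $p<\lfloor n/2\rfloor$ the Jacobian of a homeomorphism can change sign \cite{HV,CHT}. The case $p=\lfloor n/2\rfloor$ of this question of Haj\l asz was treated under additional assumptions by Goldstein and Haj\l asz \cite{GH}, and it is Open problem 9 in \cite{H}. Theorem \ref{sign} settles it for $n=4$. We do not decide the question for a single homeomorphism when $n\ge5$.

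Let us describe the proofs. For Theorem \ref{dense} we collapse the cube onto the $m$-skeleton of a fine grid, $p<m+1$. Such retractions are standard in the theory of Sobolev mappings into manifolds \cite{HL}, and squeezing onto thin sets also underlies \cite{HV,CHT}. It then suffices to approximate on the skeleton, which we do one coordinate at a time. The obstacles are the double points of a projection. Isolated double points are removed by thin spikes, which cost almost nothing for the same reason as the tentacles of \cite{BHM}. For $n=2m$ there are curves of double points. We cover them by about $J$ spikes placed alternately on the two sheets, at total cost $J^{2-m}$. This works for $m\ge3$ and just fails for $n=4$, $p=2$.

The positive results use blow-up and linking numbers, as in \cite{HM,HO,BHZ}. For $n=4$, $p=2$ we link a sphere with a whole torus of circles and cut both surfaces by a hyperplane in the target. The resulting curves are controlled by the $W^{1,2}$ energy. Concentration of energy is excluded by summing over dyadic scales; a related idea was used by Petr \cite{P} for $BV$ homeomorphisms in $\R^3$.

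\section{Preliminaries}

We write $Q_s=(-s,s)^n$, $\|x\|=\max_i|x_i|$ and $t_+=\max\{t,0\}$. Points are written as $z=(z',z_n)$, mappings as $\Phi=(\Phi',\Phi_n)$, and $\pi(z)=z'$. A dot denotes the derivative of a function of one variable. All mollifiers are smooth, even and nonnegative.

\subsection{Linking number}

Let $c_1,c_2$ be disjoint cycles in $\rn$ whose dimensions add up to $n-1$ (a $0$-cycle has total multiplicity zero). Their linking number $\Lk(c_1,c_2)$ is the intersection number of $c_2$ with a chain bounded by $c_1$. Up to a fixed sign it is the degree of $(x,y)\mapsto(x-y)/|x-y|$ on $c_1\times c_2$; see \cite[Chapter 5]{Ro} and \cite{HM}. It is bilinear, and it depends only on the homology class of either cycle in the complement of the other. It does not change under homotopies that keep the cycles disjoint. If $w$ is a homeomorphism of a ball containing both cycles into $\rn$, then
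\begin{equation}\label{lkhom}
\Lk(w(c_1),w(c_2))=\pm\Lk(c_1,c_2),
\end{equation}
with the plus sign exactly when $w$ is sense-preserving.

Let $P=\{z_2=t\}\subset\R^4$, and let $\lk$ be the linking number of $1$-cycles in $P$. It is symmetric. Let $S$ be a closed oriented surface, $w\colon S\to\R^4$ smooth, and $t$ a regular value of $w_2$. Orient $\ell=\{w_2=t\}$ as the boundary of $\{w_2<t\}$. For a suitable fixed orientation of $P$,
\begin{equation}\label{slice}
\Lk(c,w(S))=\lk(c,w(\ell))\quad\text{for every $1$-cycle }c\subset P\setminus w(S).
\end{equation}
Indeed, both sides count the intersections of $w(S)$ with a $2$-chain in $P$ bounded by $c$.

\subsection{Collapsing onto a skeleton}\label{ss:collapse}

Fix $1\le m<n$ and $s\in\N$. Let $K$ be the union of the closed $m$-dimensional faces of the lattice $\Z^n$ that lie in $\overline{Q_s}$. For a Lipschitz mapping $v$ put
$$
\|v\|_K^p=\sum_\sigma\|v\|^p_{W^{1,p}(\sigma)},
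$$
where $\sigma$ runs over these faces. Write $x_i=c_i+y_i$ with $c_i\in\frac12+\Z$ and $|y_i|\le\frac12$. Let $\lambda(x)$ be the $(m+1)$-th smallest of $|y_1|,\dots,|y_n|$. The function $\lambda$ is periodic and $1$-Lipschitz with respect to $\|\cdot\|$, and $1/\lambda\in L^q_{\rm loc}$ for $q<m+1$.

\begin{lemma}\label{collapse}
Let $1\le p<m+1$. There is $r\in W^{1,p}(Q_{s+1},\rn)$ such that:
\begin{enumerate}[\rm(i)]
\item $r$ maps each closed lattice cube into itself and $|Dr|\le C(n)/\lambda$, both up to a null set;
\item $\|v\circ r\|_{W^{1,p}(Q_s)}\le C\|v\|_K$ for every smooth $v$;
\item $r$ is a strong limit in $W^{1,p}(Q_{s+1},\rn)$ of mappings $r_\delta\in\cD(Q_{s+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\mu\le\frac12$ and $t=c+y$ as above, put
$$
\Lambda(t,\mu)=\frac12\int_{-1}^1\bigl\lfloor t+\tfrac12+\mu\tau\bigr\rfloor\,d\tau=c+\frac{y}{2\max\{|y|,\mu\}} .
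$$
Then $\Lambda(t,\frac12)=t$ and $|\partial_\mu\Lambda|\le\partial_t\Lambda\le1/(2\mu)$. With $\dist_\infty$ the distance in the norm $\|\cdot\|$, define
$$
\mu(x)=\max\bigl\{\lambda(x),\min\{\tfrac12,\dist\nolimits_\infty(x,Q_s)\}\bigr\},\qquad r(x)_i=\Lambda(x_i,\mu(x)).
$$
This gives (i).

Up to a null set and permutations of coordinates, each lattice cube in $Q_s$ splits into regions where $|y_1|,\dots,|y_m|<\lambda=|y_{m+1}|<|y_{m+2}|,\dots,|y_n|$ and the signs of $y_{m+1},\dots,y_n$ are fixed. Such a region is mapped into one face $\sigma$, with centered coordinates $(y_1,\dots,y_m)/(2\lambda)$. Integrating first in $y_1,\dots,y_m$, we bound the integral of $|v\circ r|^p+|D(v\circ r)|^p$ over it by
$$
C\|v\|^p_{W^{1,p}(\sigma)}\int_0^{1/2}\lambda^{m-p}\,d\lambda .
$$
This proves (ii).

Let $\Lambda_\delta$ be the mollification of $\Lambda$ in $t$ at scale $\delta$. By the integral formula it is smooth in both variables, and it has the three properties of $\Lambda$ listed above. Let $\mu_\delta$ be the mollification of $\max\{\mu,\delta\}$ at scale $\delta$. Then $\max\{\delta,\mu/2\}\le\mu_\delta\le\frac12$ and $\sum_i|\partial_i\mu_\delta|\le1$. Put
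$$
r_\delta(x)_i=\delta x_i+(1-\delta)\Lambda_\delta(x_i,\mu_\delta(x)).
$$
We have $Dr_\delta=\operatorname{diag}(d_1,\dots,d_n)+b\otimes\nabla\mu_\delta$ with $|b_i|<d_i$, so
$$
\det Dr_\delta=d_1\cdots d_n\Bigl(1+\sum_i\frac{b_i}{d_i}\,\partial_i\mu_\delta\Bigr)>0 .
$$
For small $\delta$ the mapping $r_\delta$ is the identity outside a compact subset of $Q_{s+1}$. A proper local diffeomorphism of $\rn$ is a diffeomorphism, so $r_\delta\in\cD(Q_{s+1})$.

Clearly $r_\delta\to r$ a.e.\ and $|Dr_\delta|\le C/\lambda\in L^p(Q_{s+1})$. It remains to check that $Dr_\delta\to Dr$ a.e. Near almost every point, $\mu$ is positive and affine, $\mu_\delta=\mu$ for small $\delta$, and for each $i$ we have $0<|y_i|<\frac12$ and either $|y_i|\ne\mu$ or $|y_i|\equiv\mu$. In the first case $\Lambda$ is smooth near $(x_i,\mu(x))$ and the convergence is clear. In the second case the $i$-th component of $r$ is locally constant and $\nabla\mu=\sgn(y_i)e_i$. The explicit formula gives
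$$
\bigl|(\partial_t+\sgn(y_i)\partial_\mu)\Lambda(x_i+\tau,\mu)\bigr|\le|\tau|/\mu^2
$$
for small $\tau$, so the gradient of the $i$-th component of $r_\delta$ tends to zero. Dominated convergence yields (iii).
\end{proof}

\subsection{Monotone extension}\label{ss:monotone}

Let $\cDb$ be the set of Lipschitz mappings $v$ such that $\inf\{\|v-\Phi\|_K:\Phi\in\cD(Q_s)\}=0$. Fix a cube $A=[-a,a]^n\subset Q_s$. We call a Lipschitz function $g$ on $\rn$ \emph{admissible} if $g(z)=z_n$ outside $A$ and $|g|\le a$ on $A$. Its envelopes
$$
g^-(z)=\inf_{t\ge0}g(z+te_n),\qquad g^+(z)=\sup_{t\ge0}g(z-te_n)
$$
are admissible and nondecreasing in $z_n$, and $g^-\le g\le g^+$. On every vertical line on which $g=z_n$ we also have $g^\pm=z_n$.

\begin{lemma}\label{monotone}
Let $\Theta\in\cD(Q_s)$, $X=\Theta(K)\cap A$, and let $g$ be admissible. Assume that
\begin{enumerate}[\rm(a)]
\item $g(z)\le g(w)$ whenever $z,w\in X$, $z'=w'$ and $z_n<w_n$;
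\item each point of $X$ has a neighborhood in which either $g=z_n$ or $\pi|_X$ is bilipschitz.
\end{enumerate}
Then $(\Theta',g\circ\Theta)\in\cDb$.
\end{lemma}

\begin{proof}
We may assume $X\neq\emptyset$. Fix $\tau\in(0,1)$ and put $g_\tau=(1-\tau)g+\tau z_n$ and $\varrho(z,w)=|z'-w'|+(z_n-w_n)_+$. We claim that for some $L$
\begin{equation}\label{onesided}
g_\tau(z)-g_\tau(w)\le L\varrho(z,w)\quad\text{for all }z,w\in X .
\end{equation}
Otherwise there are pairs that violate \eqref{onesided} with $L\to\infty$ and converge to some $(z,w)$. Then $\varrho(z,w)=0$ and $g_\tau(z)\ge g_\tau(w)$, so $z=w$ by (a). But \eqref{onesided} holds near $z$ by (b), a contradiction.

As in McShane's extension, put
$$
H_0(z)=\min_{w\in X}\bigl(g_\tau(w)+L\varrho(z,w)\bigr),\qquad H=\max\bigl\{g_\tau^-,\min\{H_0,g_\tau^+\}\bigr\}.
$$
The function $H$ is admissible and nondecreasing in $z_n$. It equals $g_\tau$ on $X$ and outside $A$, hence on $\Theta(K)$.

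Let $H_\delta$ be the mollifications of $H$. The functions $H_\delta\circ\Theta$ converge to $H\circ\Theta$ uniformly, with bounded Lipschitz constants, and so weakly in $W^{1,p}$ on all faces. By Mazur's lemma, there is a convex combination $\tilde H$ of the $H_\delta$, with $\delta$ small, for which $\|(\tilde H-H)\circ\Theta\|_K$ is as small as we wish. For every $\tau'\in(0,1)$ the mapping $\Psi(z)=(z',(1-\tau')\tilde H(z)+\tau' z_n)$ belongs to $\cD(Q_s)$. The mappings $\Psi\circ\Theta$ show that $(\Theta',g_\tau\circ\Theta)\in\cDb$. Finally let $\tau\to0$.
\end{proof}

\section{Weak density of diffeomorphisms: counterexample in Theorem \ref{main}}

In this section \eqref{R} fails. We put $m=1$ if $n=4$ and $m=\lfloor n/2\rfloor$ if $n\ge5$. Then $p<m+1$, and we are in one of three cases:
\begin{enumerate}[\rm(A)]
\item $n=4$ and $m=1$;
\item $n=2m+1$, $m\ge2$ and $p\le m$;
\item $n=2m$, $m\ge3$ and $p\le m$.
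\end{enumerate}
We keep the notation of Subsections \ref{ss:collapse} and \ref{ss:monotone}.

\subsection{Approximation on the skeleton}

We use the logarithmic cut-off functions
$$
b_{c,\rho}(x)=\min\Bigl\{1,\frac1J\Bigl(\log\frac{\rho}{|x-c|}\Bigr)_+\Bigr\},\qquad J\in\N .
$$
Such a function equals $1$ on $B(c,\rho e^{-J})$ and vanishes outside $B(c,\rho)$. On every $m$-plane $E$ through $c$,
\begin{equation}\label{cap}
\int_E|Db_{c,\rho}|^m\,d\cH^m\le CJ^{1-m}.
\end{equation}

\begin{prop}\label{one}
Let $\Phi\in\cD(Q_s)$. Let $h$ be a smooth function such that $|h|<s$ on $Q_s$ and $h(x)=x_n$ outside a compact subset of $Q_s$. Then $(\Phi',h)\in\cDb$.
\end{prop}

\begin{proof}
The smooth function $g=h\circ\Phi^{-1}$ is admissible for a large enough cube $A\subset Q_s$. We have to prove that $(\Phi',g\circ\Phi)\in\cDb$. We are free to make changes of $\Phi$ and $g$ that alter this mapping arbitrarily little in $\|\cdot\|_K$.

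\smallskip
\emph{Step 1: General position.}
Choose an open set $O$ with $\Phi^{-1}(A)\subset O$ and $\overline O\subset Q_s$, and $\chi\in C^\infty_c(Q_s)$ with $\chi=1$ on $O$. Keeping $g$ fixed, we replace $\Phi$ by $\Phi+\chi q$, where $q$ is a small polynomial mapping of degree at most two. The new mapping is still in $\cD(Q_s)$ and satisfies $\Phi^{-1}(A)\subset O$.

The values of $q$ at three distinct points can be prescribed freely, and so can its derivative at one point. By the parametric transversality theorem \cite[Chapter 2, \S3]{GP}, almost every small $q$ therefore gives the following properties. Here $E,E_1,E_2$ are affine planes spanned by faces of $K$ of any dimension.
\begin{enumerate}[\rm(G1)]
\item The pairs $(x,y)\in(E_1\cap O)\times(E_2\cap O)$ with $x\ne y$ and $\Phi'(x)=\Phi'(y)$ form a submanifold of dimension $\dim E_1+\dim E_2-(n-1)$. It is empty if this number is negative.
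\item No three distinct points of $K\cap O$ have the same image under $\Phi'$. This uses $3m<2(n-1)$.
\item For each proper coordinate subspace $V$, the points $x\in E\cap O$ with $D\Phi(x)^{-1}e_n\in V$ form a relatively closed submanifold of dimension $\dim E-(n-\dim V)$. It is empty if this number is negative.
\end{enumerate}

Let $x\in K\cap O$ lie in the relative interior of a $j$-dimensional face. Two points of $K$ near $x$ lie in $m$-faces containing this face. Their difference thus belongs to the sum $V$ of the tangent spaces of these $m$-faces, and $\dim V\le 2m-j$. The kernel of $D\Phi'(x)$ is spanned by $D\Phi(x)^{-1}e_n$. If this vector lies in none of these spaces $V$, then $\Phi'|_K$ is bilipschitz near $x$. By (G3), for proper $V$ the exceptional points form a set of dimension at most $2m-n$. The equality $V=\rn$ is possible only at vertices in case (C).

Put $X=\Phi(K)\cap A$. We conclude that there is a finite set $F\subset X$, empty in cases (A) and (B), such that $\pi|_{\Phi(K)}$ is bilipschitz near each point of $X\setminus F$.

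\smallskip
\emph{Step 2: Removing finitely many vertical lines.}
Let $\zeta\in\R^{n-1}$. We claim that in cases (B) and (C) every admissible $g$ can be replaced by an admissible $g_2$ such that
\begin{itemize}
\item $g_2=z_n$ on $\pi^{-1}(W_0)$ for a neighborhood $W_0$ of $\zeta$, and also wherever $g=z_n$;
\item $\|(g_2-g)\circ\Phi\|_K$ is arbitrarily small.
\end{itemize}
By (G2), at most two points $c\in K$ satisfy $\Phi(c)\in X\cap\pi^{-1}(\zeta)$. Let $b$ be the sum of the functions $b_{c,1/J}$ over these points, with $J$ large, and put
$$
g_1=z_n+(1-b\circ\Phi^{-1})(g-z_n).
$$
Since $m\ge2$ and $p\le m$, \eqref{cap} gives $\|(g_1-g)\circ\Phi\|_K\to0$ as $J\to\infty$. By compactness of $X$ we have $g_1=z_n$ on $\Phi(K)\cap\pi^{-1}(W_1)$ for some neighborhood $W_1$ of $\zeta$. Take a smooth $\xi\colon\R^{n-1}\to[0,1]$ that vanishes near $\zeta$ and equals $1$ outside $W_1$. Then $g_2=z_n+\xi(z')(g_1-z_n)$ agrees with $g_1$ on $\Phi(K)$, and the claim follows.

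Applying this to the points of $\pi(F)$, we may assume that $g=z_n$ on $\pi^{-1}(W)$ for an open set $W\supset\pi(F)$. If $F=\emptyset$, we take $W=\emptyset$. Condition (b) of Lemma \ref{monotone} now holds, and (a) can fail only for the images of pairs in
$$
Z=\bigl\{(x,y)\in K\times K:\ \Phi(x),\Phi(y)\in A,\ \ \Phi'(x)=\Phi'(y)\notin W,\ \ \Phi_n(x)<\Phi_n(y)\bigr\}.
$$
This set is compact, since $\pi$ is locally injective on $X\setminus F$.

By (G1), $Z$ is empty in case (A) and finite in case (B). In case (B) we apply the claim again and enlarge $W$ so that $Z$ becomes empty. In both cases Lemma \ref{monotone} finishes the proof.

In case (C), only finitely many pairs in $Z$ contain a point of an $(m-1)$-face, by (G1). We remove them in the same way. From now on all points that occur in $Z$ lie in the relative interiors of $m$-faces.

\smallskip
\emph{Step 3: Alternating spikes in case {\rm(C)}.}
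Consider the pairs $(x,y)$ of points of $O$ in the relative interiors of $m$-faces such that $\Phi'(x)=\Phi'(y)$, $\Phi_n(x)<\Phi_n(y)$, and $D\Phi'$ is injective on the faces at $x$ and at $y$. By (G1) they form a one-dimensional manifold, and it contains $Z$. Hence $Z$ is contained in a finite disjoint union $\Gamma$ of compact arcs and circles in this manifold. Parametrize each of them regularly by $t\mapsto(x(t),y(t))$, $t\in[0,1]$.

The identity $D\Phi'(x)\dot x=D\Phi'(y)\dot y$ shows that neither $\dot x$ nor $\dot y$ vanishes. By (G2), the maps $(x,y)\mapsto x$ and $(x,y)\mapsto y$ are therefore embeddings of $\Gamma$ with disjoint images.

For each component of $\Gamma$, divide $[0,1]$ into $2J$ equal consecutive intervals $I_l$ with midpoints $t_l$. Define $n$-dimensional balls $B_l=B(c_l,\rho_l)$ by
$$
(c_l,\rho_l)=\begin{cases}\bigl(x(t_l),\ \frac35|I_l|\,|\dot x(t_l)|\bigr)&\text{for $l$ odd},\\[2pt]
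\bigl(y(t_l),\ \frac35|I_l|\,|\dot y(t_l)|\bigr)&\text{for $l$ even}.\end{cases}
$$
We suppress the index of the component. There are at most $CJ$ balls and $\rho_l\le C/J$. Here and below $C$ does not depend on $J$. For large $J$ we have
\begin{equation}\label{cover}
x(I_l)\subset B_l\ \text{ for $l$ odd},\qquad y(I_l)\subset B_l\ \text{ for $l$ even}.
\end{equation}
The enlarged balls $\frac32B_l$ are then pairwise disjoint. Indeed, neighboring centers on one curve are at distance $(2+o(1))|I_l||\dot x|$, while the enlarged radii are $\frac9{10}|I_l||\dot x|$, and similarly for $y$. Each enlarged ball lies in $Q_s$ and meets $K$ only in the interior of the face containing its center.

Choose a smooth $\vartheta\colon[0,\infty)\to[0,\infty)$ such that
$$
\vartheta(t)=e^Jt\ \text{ for }t\le e^{-J},\qquad\vartheta(t)=t\ \text{ for }t\ge\tfrac75,\qquad0<\dot\vartheta(t)\le C/t\ \text{ for }0<t\le\tfrac32 .
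$$
Let $\theta\in\cD(Q_s)$ be the identity outside the balls $\frac32B_l$, and inside them put
$$
\theta(c_l+\rho_lt\omega)=c_l+\rho_l\vartheta(t)\omega,\qquad|\omega|=1 .
$$
Then $\theta(K)=K$, and $\theta$ maps $B(c_l,\rho_le^{-J})$ onto $B_l$. Since $|D\theta|\le C/\max\{t,e^{-J}\}$, we have
\begin{equation}\label{theta}
\int_{K\cap\frac32B_l}|D\theta|^m\,d\cH^m\le C\rho_l^mJ\le CJ^{1-m}.
\end{equation}

Put $\Theta=\Phi\circ\theta$ and $\beta_l=b_{c_l,\rho_l}\circ\Theta^{-1}$. Then $\beta_l=1$ on $\Phi(B_l)$ and $\beta_l=0$ outside $\Phi(\frac32B_l)$. Define
$$
\tilde g=g+\sum_{l\text{ odd}}\beta_l\,(g^--g)+\sum_{l\text{ even}}\beta_l\,(g^+-g).
$$
This function is admissible and $g^-\le\tilde g\le g^+$. In particular $\tilde g=z_n$ on $\pi^{-1}(W)$. Let $(x,y)\in Z$, $z=\Phi(x)$ and $w=\Phi(y)$. By \eqref{cover}, either
$$
\tilde g(z)=g^-(z)\le g^-(w)\le\tilde g(w)\qquad\text{or}\qquad\tilde g(z)\le g^+(z)\le g^+(w)=\tilde g(w).
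$$
Since $\Theta(K)=\Phi(K)$, Lemma \ref{monotone} gives $(\Theta',\tilde g\circ\Theta)\in\cDb$.

The difference $v=(\Theta',\tilde g\circ\Theta)-(\Phi',g\circ\Phi)$ vanishes outside the balls $\frac32B_l$. In $\frac32B_l$ we have
$$
\tilde g\circ\Theta=g\circ\Phi\circ\theta+b_{c_l,\rho_l}\cdot(g^\pm-g)\circ\Phi\circ\theta,
$$
where $g$, $g^\pm$ and $\Phi$ are fixed Lipschitz maps. Thus $|v|+|Dv|\le C(1+|D\theta|+|Db_{c_l,\rho_l}|)$ a.e.\ on the face, with $Dv$ the tangential derivative. By \eqref{cap} and \eqref{theta},
$$
\int_K\bigl(|v|^m+|Dv|^m\bigr)\,d\cH^m\le CJ\cdot J^{1-m}=CJ^{2-m}.
$$
This tends to zero because $m\ge3$. As $p\le m$, the proof is complete.
\end{proof}

\begin{prop}\label{strongskel}
Let $f\colon\rn\to\rn$ be smooth and equal to the identity outside a compact subset of $Q_s$, with $f(Q_s)\subset Q_s$. Then $f\circ r$ is a strong limit in $W^{1,p}(Q_{s+1},\rn)$ of mappings in $\cD(Q_{s+1})$.
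\end{prop}

\begin{proof}
Let $F_i=(f_1,\dots,f_i,x_{i+1},\dots,x_n)$, where $f_1,\dots,f_n$ are the components of $f$. Clearly $F_0=\id\in\cDb$. Suppose that $\Phi_j\in\cD(Q_s)$ and $\|\Phi_j-F_{i-1}\|_K\to0$. Replace the $i$-th component of $\Phi_j$ by $f_i$. The resulting mappings lie in $\cDb$ by Proposition \ref{one}, applied to the $i$-th coordinate, and they converge to $F_i$. By induction $f\in\cDb$.

Now let $\Phi_j\in\cD(Q_s)$ satisfy $\|\Phi_j-f\|_K\to0$. Since $(\Phi_j-f)\circ r$ vanishes outside $Q_s$, Lemma \ref{collapse}(ii) gives $\Phi_j\circ r\to f\circ r$ in $W^{1,p}(Q_{s+1})$. For fixed $j$, the mappings $\Phi_j\circ r_\delta\in\cD(Q_{s+1})$ converge to $\Phi_j\circ r$ in $W^{1,p}(Q_{s+1})$ by Lemma \ref{collapse}(iii).
\end{proof}

\subsection{Passing to the weak limit}

\begin{proof}[Proof of Theorem \ref{dense}]
The class in (i) is closed and convex, so it contains all weak limits of sequences in $\cD(Q)$. For the converse and for (ii), we first find smooth mappings $f^j\to f$ in $W^{1,p}(\Omega)$, where $\Omega=Q$ in case (i). We require that $f^j$ maps a cube $Q^j\supset\Omega$, centered at the origin, into itself and equals the identity outside a compact subset of $Q^j$. In case (i) we extend $f$ by the identity, mollify $tf(x/t)$ with $t<1$ close to $1$, and take $Q^j=Q$. In case (ii) we use the density of $\id+C_c^\infty(\rn,\rn)$ and take $Q^j$ large.

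Divide $Q^j$ into $(2s+2)^n$ cubes of side $\eps$. For large $s$, the rescaled Proposition \ref{strongskel} shows that $f^j(\eps r(\cdot/\eps))$ is a strong limit of mappings in $\cD(Q^j)$. So it suffices to choose $\eps=\eps_j$ such that $u_j=f^j(\eps_jr(\cdot/\eps_j))$ converges weakly to $f$.

Put $\omega_j(x)=C(n)/\lambda(x/\eps_j)$. By Lemma \ref{collapse}(i), for small $\eps_j$ we have
$$
|u_j-f^j|\le1/j\quad\text{and}\quad|Du_j|\le(|Df^j|+1)\,\omega_j .
$$
The rescalings of the periodic function $\lambda^{-p}$ converge weakly in $L^1(\Omega)$ to its mean. Hence we may also require that
$$
\int_\Omega\varphi\,\omega_j^p\le C\int_\Omega\varphi+\frac1j\quad\text{for }\varphi=(|Df^j|+1)^p\text{ and }\varphi=(|Df^j|-t)_+,\ t=1,\dots,j,
$$
with $C=C(n,p)$. Then $u_j\to f$ in $L^p(\Omega)$ and $u_j$ is bounded in $W^{1,p}(\Omega)$. This settles the case $p>1$.

If $p=1$, then for every measurable $G\subset\Omega$ and integers $j\ge t\geq1$,
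$$
\int_G|Du_j|\le(t+1)\int_G\omega_j+C\int_\Omega(|Df^j|-t)_++\frac1j .
$$
The functions $\omega_j$ are bounded in $L^{3/2}(\Omega)$, and $Df^j$ converges in $L^1(\Omega)$. Thus the sequence $Du_j$ is equiintegrable and $u_j\rightharpoonup f$ in $W^{1,1}$.
\end{proof}

\subsection{Counterexample in Theorem \ref{main}}

\begin{proof}[Construction of the counterexample]
We first construct a continuous $\psi\in W^{1,p}(Q,\rn)$ with $\psi(x)=x$ on $\partial Q$, $\|\psi(x)\|\le5$ and $J_\psi<0$ a.e. Since $p<n$, we can fix $\delta\in(0,1)$ with $2^p\delta^{n-p}<1$. Let $\varrho$ be piecewise linear with nodes $\varrho(0)=0$, $\varrho(\delta)=2$, $\varrho(1)=1$, and put $\phi(x)=\varrho(\|x\|)x/\|x\|$. Then $\phi$ is the identity on $\partial Q$ and a homothety on $Q_\delta$. Its Jacobian $\dot\varrho\,(\varrho/\|x\|)^{n-1}$ is negative a.e.\ in $Q\setminus Q_\delta$.

Start with $\psi_0=\id$ and call $Q$ active. Suppose that on each active cube $c+\rho Q$ the mapping $\psi_j$ is a homothety $T$. There we put
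$$
\psi_{j+1}(x)=T\bigl(c+\rho\,\phi((x-c)/\rho)\bigr),
$$
and we divide $c+\rho Q_\delta$ into $4^n$ equal cubes, which are active at the next stage. Elsewhere $\psi_{j+1}=\psi_j$. At stage $j$ the active cubes have $\rho=(\delta/4)^j$ and total measure $\delta^{nj}|Q|$, and the homotheties have ratio $(2/\delta)^j$. Therefore
$$
\|\psi_{j+1}(x)-\psi_j(x)\|\le2^{1-j},\qquad\int_Q|D\psi_{j+1}-D\psi_j|^p\le C(2^p\delta^{n-p})^j .
$$
The limit $\psi$ has the required properties.

With the reflection $R(x)=(-x_1,x_2,\dots,x_n)$ define
$$
f(x)=\begin{cases}(2\|x\|-1)\,x/\|x\|&\text{for }\frac12\le\|x\|\le1,\\[2pt]
\frac16(2-4\|x\|)\,R(x)/\|x\|&\text{for }\frac14\le\|x\|\le\frac12,\\[2pt]
\frac16R(\psi(4x))&\text{for }\|x\|\le\frac14 .\end{cases}
$$
This is a continuous $W^{1,p}$ mapping of $\overline Q$ into itself, with $f(x)=x$ on $\partial Q$ and $J_f>0$ a.e. By Theorem \ref{dense} it is a weak limit of mappings in $\cD(Q)$. Each of the disjoint sets
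$$
G_1=\{\tfrac14<\|x\|<\tfrac12\},\qquad G_2=\{\tfrac12<\|x\|<\tfrac7{12}\}
$$
is mapped onto $Q_{1/6}\setminus\{0\}$ by a locally bilipschitz bijection. Hence $f$ is not one-to-one on any set of full measure.
\end{proof}

\begin{remark}\label{strong}
This $f$ is not a strong limit of homeomorphisms, even in $W^{1,1}$. Suppose that homeomorphisms $f_k$ converge to it strongly. By Egorov's theorem, along a subsequence $f_k\to f$ and $Df_k\to Df$ uniformly on compact sets $G\subset G_1\cup G_2$ of almost full measure. By the area formula,
$$
\int_GJ_f=\lim_k\int_G|J_{f_k}|\le\limsup_k|f_k(G)|\le|f(G)|\le|Q_{1/6}| .
$$
This contradicts $\int_{G_1\cup G_2}J_f=2|Q_{1/6}|$.
\end{remark}

\section{Positive statements}

In this section we assume \eqref{R} and put $m=\lfloor n/2\rfloor$.

\subsection{Stability of the linking number}

Let $\Sigma$ be the unit sphere in $\operatorname{span}\{e_1,\dots,e_{m+1}\}$. Let $\gamma$ be the sphere with center $e_1$ and radius $\frac12$ in $\operatorname{span}\{e_1,e_{m+2},\dots,e_n\}$. Both have dimension at most $m$, and $\Lk(\gamma,\Sigma)=\pm1$.

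If $(n,p)\ne(4,2)$, put $T=\gamma$. If $(n,p)=(4,2)$, let $T$ be the torus obtained by rotating $\gamma$ in the $(x_1,x_2)$-plane:
$$
T=\Bigl\{x\in\R^4:\ x_3=0,\ \Bigl(\sqrt{x_1^2+x_2^2}-1\Bigr)^2+x_4^2=\tfrac14\Bigr\}.
$$
In both cases $\dist(T,\Sigma)=\frac12$. Let $U_\Sigma,U_T\subset B(0,2)$ be the open $\frac1{10}$-neighborhoods of $\Sigma$ and $T$, and let $U=U_\Sigma\cup U_T$. Put $\eta=10^{-3}$.

\begin{lemma}\label{link}
There is $\eps=\eps(n,p)>0$ with the following property. Let $w\in W^{1,p}(U,\rn)$ be continuous with $w(U_\Sigma)\cap w(U_T)=\emptyset$, and put $d(x)=|w(x)-x|$. If
\begin{equation}\label{small}
\bigl|\{d>\eta/2\}\bigr|+\int_{\{\eta/2<d<11\}}|Dw|^p<\eps,
\end{equation}
then $\Lk(w(\gamma),w(\Sigma))=\Lk(\gamma,\Sigma)$.
\end{lemma}

Note that nothing is assumed about $Dw$ where $d$ is small or large.

\begin{proof}
Put $M=\Sigma\cup T$. We mollify $w$ at a small scale and then replace it by $w(\cdot+y)-y$, where $|y|<\frac1{20}$ is chosen by Fubini's theorem. Neither operation changes the linking number. So we may assume that $w\colon M\to\rn$ is smooth, $w(\Sigma)\cap w(T)=\emptyset$, and
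\begin{equation}\label{smallM}
\int_{M\cap\{d>\eta\}}1+\int_E|Dw|^p\le C\eps,\qquad E=M\cap\{\eta<d<10\}.
\end{equation}
The integrals are taken with respect to surface measure, and $Dw$ is now the tangential derivative. The function $u=\min\{(d-\eta)_+,\eta\}$ satisfies $\|u\|^p_{W^{1,p}(M)}\le C\eps$.

If $(n,p)\ne(4,2)$, then $p>m$ or $m=1$, so $W^{1,p}(M)$ embeds into $L^\infty(M)$. For small $\eps$ we get $u<\eta$, that is $d<2\eta$, on $M$. The linear homotopy from $w$ to the identity proves the lemma. From now on $n=4$ and $p=2$.

\smallskip
\emph{Step 1: Cutting by a hyperplane.}
By the coarea formula and \eqref{smallM},
$$
\int_0^\eta\int_{E\cap\{w_2=t\}}(1+|Dw|)\,d\cH^1\,dt\le\int_E(1+|Dw|)\,|Dw|\le C\eps .
$$
For small $\eps$, Sard's theorem gives a regular value $t\in(0,\eta)$ of $w_2$ such that $\ell=M\cap\{w_2=t\}$ satisfies
\begin{equation}\label{length}
\int_{E\cap\ell}(1+|Dw|)\,d\cH^1<\eta .
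\end{equation}
The set $\ell$ consists of finitely many closed curves, which we orient as the boundary of $\{w_2<t\}$. Their images lie in $P=\{z_2=t\}$.

By \eqref{length} the set $d(E\cap\ell)$ has measure less than $\eta$. Hence $d|_\ell$ omits a value $d_1\in(2\eta,3\eta)$ and a value $d_2\in(8,9)$. We call a component of $\ell$ \emph{near} if $d<d_1$ on it, \emph{far} if $d>d_2$ on it, and \emph{short} otherwise. Short components lie in $E$. By \eqref{length}, their total length and the total length of their images are less than $\eta$.

\smallskip
\emph{Step 2: The near components.}
The hyperplane $\{x_2=0\}$ cuts $T$ in $\gamma\cup(-\gamma)$, and it cuts $\Sigma$ in a circle $\kappa$. We orient these circles as the boundary of $M\cap\{x_2<0\}$. Put $\gamma_t=\gamma+te_2$ and $\kappa_t=\kappa+te_2$. By \eqref{slice},
\begin{equation}\label{model}
\lk(\gamma_t,\kappa_t)=\Lk(\gamma,\Sigma).
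\end{equation}
The set $M\cap\{|x_2|\le10\eta\}$ consists of three annuli $T_+\supset\gamma$, $T_-\supset-\gamma$ and $\Sigma_0\supset\kappa$. Each of them is fibered by circular arcs that join its two boundary circles, and the retraction along these arcs onto the middle circle moves points by at most $20\eta$. Near components lie in these annuli, because $|x_2-t|\le d<3\eta$ on them.

For small $\eps$, Fubini's theorem and the embedding $W^{1,1}\subset L^\infty$ on arcs give a fiber of $T_+$ on which $u<\eta$, that is, $d<2\eta$. This arc starts in $\{w_2<t\}$, ends in $\{w_2>t\}$, and meets only near components. So the sum of the near components in $T_+$ has the same intersection number with the arc as $\gamma$ has. Therefore this sum is homologous to $\gamma$ in $T_+$. In the same way, the sum of the near components in $\Sigma_0$ is homologous to $\kappa$ in $\Sigma_0$.

On near components, $w$ differs by at most $24\eta$ from the retraction followed by the translation by $te_2$. By the linear homotopy, the images of the two sums are homologous to $\gamma_t$ and to $\kappa_t$ within the respective $24\eta$-neighborhoods of these circles in $P$.

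\smallskip
\emph{Step 3: A separating torus.}
Near components in $T_+$ are mapped to within distance $24\eta<\frac1{20}$ of $\gamma_t$. The other near components are mapped to distance more than $\frac1{10}$ from $\gamma_t$. Far components are mapped outside $B(0,6)$. On the short components, the values of $\dist(w(\cdot),\gamma_t)$ form a set of measure less than $\eta$. Hence there is $\rho\in(\frac1{20},\frac1{10})$ such that $w(\ell)$ does not meet the boundary of the solid torus
$$
V=\{z\in P:\dist(z,\gamma_t)<\rho\}.
$$
Write $\ell\cap\Sigma=\alpha+\alpha^*$ and $\ell\cap T=\beta+\beta^*$, where $\alpha$ and $\beta$ consist of the components mapped into $V$. Then $w(\alpha^*)$ and $w(\beta^*)$ lie outside $\overline V$. We record three facts.
\begin{enumerate}[(1)]
\item The cycle $\alpha$ consists of short components only. Hence $w(\alpha)$ bounds in $V$.
\item The cycle $\beta$ consists of the near components in $T_+$ and of short components. A short component bounds in $T$, and its image bounds in $V$. Hence $\beta$ is homologous to $\gamma$ in $T$, and $w(\beta)$ is homologous to $\gamma_t$ in $V$.
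\item We have $\lk(\gamma_t,w(\alpha^*))=\lk(\gamma_t,\kappa_t)$. Indeed, the near components give this value by Step 2. The image of a short component of $\alpha^*$ lies in a ball disjoint from $\gamma_t$. The image of a far component misses the flat disc bounded by $\gamma_t$.
\end{enumerate}

\smallskip
\emph{Step 4: Computing the linking number.}
Since $\Sigma$ is a sphere, $\alpha$ bounds in $\Sigma$. So $w(\alpha)$ bounds in the complement of $w(T)$. By \eqref{slice} and (1),
$$
0=\Lk(w(\alpha),w(T))=\lk(w(\alpha),w(\beta))+\lk(w(\alpha),w(\beta^*))=\lk(w(\alpha),w(\beta)).
$$
Using this together with (2), \eqref{slice}, (3) and \eqref{model}, we obtain
\begin{align*}
\Lk(w(\gamma),w(\Sigma))&=\Lk(w(\beta),w(\Sigma))=\lk(w(\beta),w(\alpha))+\lk(w(\beta),w(\alpha^*))\\
&=\lk(\gamma_t,w(\alpha^*))=\lk(\gamma_t,\kappa_t)=\Lk(\gamma,\Sigma).\qedhere
\end{align*}
\end{proof}

\subsection{Blow-up without concentration}

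The functions $|Df_k|^p$ need not be equiintegrable. However, \eqref{small} involves only displacements of one order of magnitude, and the energy cannot be large at all orders at once.

We use the Lusin property of Sobolev mappings \cite[Section 6.6]{EG}. There are $h^i\in C^1(\rn,\rn)$ and measurable sets $\Omega_i$, $i\in\N$, covering almost all of $\Omega$, such that $f=h^i$ and $Df=Dh^i$ on $\Omega_i$. We may assume that each point of $\Omega_i$ is a density point of $\Omega_i$.

\begin{lemma}\label{blowup}
Let $f_k\rightharpoonup f$ in $W^{1,p}(\Omega,\rn)$. There are a subsequence and a null set $N\supset\Omega\setminus\bigcup_i\Omega_i$ with the following property. For $a\in\Omega\setminus N$ put
$$
d_k(x)=|f_k(x)-f(a)-Df(a)(x-a)| .
$$
Then for every $L>1$,
$$
\lim_{\rho\to0}\limsup_{k\to\infty}\rho^{-n}\Bigl(\bigl|B(a,L\rho)\cap\{d_k>\rho/L\}\bigr|+\int_{B(a,L\rho)\cap\{\rho/L<d_k<L\rho\}}|Df_k|^p\Bigr)=0 .
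$$
\end{lemma}

\begin{proof}
Pass to a subsequence such that for all $i,j\in\N$ the measures
$$
|Df_k|^p\,\mathbf 1_{\Omega\cap\{2^{-j-1}<|f_k-h^i|\le2^{-j}\}}\,dx
$$
converge weakly$^*$ on $\rn$ to measures $\nu_{ij}$. For fixed $i$ and $k$ the sets above are pairwise disjoint, so
$$
\sum_j\nu_{ij}(\rn)\le\sup_k\int_\Omega|Df_k|^p<\infty .
$$
By Fubini's theorem, for every $l\in\N$,
$$
\int_{\rn}\sum_j2^{jn}\nu_{ij}\bigl(\overline B(a,l2^{-j})\bigr)\,da=|B(0,l)|\sum_j\nu_{ij}(\rn)<\infty .
$$
Hence, for $a$ outside a null set and all $i,l\in\N$,
\begin{equation}\label{decay}
\lim_{j\to\infty}2^{jn}\nu_{ij}\bigl(\overline B(a,l2^{-j})\bigr)=0 .
\end{equation}

Let $a\in\Omega_i$ be such a point. For small $\rho$ we have
$$
|h^i(x)-f(a)-Df(a)(x-a)|<\frac{\rho}{2L}\quad\text{on }B(a,L\rho).
$$
Since $f_k\to f$ locally in measure, the upper limit in $k$ of the first term is at most $|B(a,L\rho)\setminus\Omega_i|=o(\rho^n)$. On the domain of integration of the second term we have $\rho/(2L)<|f_k-h^i|<2L\rho$. So its upper limit is at most
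$$
\sum_{j:\ \rho/(2L)<2^{-j}<4L\rho}\nu_{ij}\bigl(\overline B(a,2L^22^{-j})\bigr).
$$
The number of terms is bounded in terms of $L$, and each term is $o(\rho^n)$ by \eqref{decay}.
\end{proof}

\subsection{Injectivity and orientation}

Let $f_k\rightharpoonup f$ be homeomorphisms. Take the subsequence and the set $N$ from Lemma \ref{blowup}. For $a\in\Omega\setminus N$ with $J_f(a)\ne0$ define
$$
w_a(x)=\frac{f_k\bigl(a+\rho\,Df(a)^{-1}x\bigr)-f(a)}{\rho},\qquad x\in B(0,2).
$$
By Lemma \ref{blowup}, with $L$ large, and by a linear change of variables, $w_a$ satisfies \eqref{small} on $B(0,2)$ with $\eps/2$ in place of $\eps$, for every small $\rho$ and all large $k$ (depending on $\rho$).

\begin{proof}[Proof of the positive part of Theorem \ref{main}]
Suppose that $a\ne b$ lie in $\{J_f\ne0\}\setminus N$ and $f(a)=f(b)$. Choose a small $\rho$ and a large $k$ that work for both points. Since $f_k$ is injective and $f(a)=f(b)$, the sets $w_a(B(0,2))$ and $w_b(B(0,2))$ are disjoint for small $\rho$. Apply Lemma \ref{link} to the mapping equal to $w_a$ on $U_\Sigma$ and to $w_b$ on $U_T$. We get
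$$
\Lk(w_b(\gamma),w_a(\Sigma))=\pm1 .
$$
But $w_b(\gamma)$ bounds in $w_b(B(0,2))$, so this linking number is zero. Thus $f$ is one-to-one on $\{J_f\ne0\}\setminus N$.

The set $f(\{J_f=0\}\setminus N)$ consists of critical values of the $C^1$ mappings $h^i$, so it has measure zero. Every $y$ outside this set has at most one preimage in $\Omega\setminus N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sign}]
Suppose that all $f_k$ are sense-preserving and that $J_f(a)<0$ for some $a\in\Omega\setminus N$. Then $w_a$ is a sense-reversing homeomorphism, and \eqref{lkhom} gives
$$
\Lk(w_a(\gamma),w_a(\Sigma))=-\Lk(\gamma,\Sigma)\neq0 .
$$
This contradicts Lemma \ref{link}, so $J_f\ge0$ a.e. For a single homeomorphism of a domain, compose it with a reflection if it is sense-reversing, and apply this result to a constant sequence on relatively compact subdomains. The last assertion is a special case of Theorem \ref{dense}(ii).
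\end{proof}

\end{document}
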